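\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\im}{{\rm i}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
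\newcommand{\cW}{\mathcal W}

\numberwithin{equation}{section}

\begin{document}

\title{Resolution of large solutions of generic discrete NLS into breathers and radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the asymptotics of all $l^2$ solutions, of any size, of discrete nonlinear Schr\"odinger equations on $\Z^d$, $d\geq2$. The nonlinearity is any gauge invariant polynomial, for instance the cubic one, and the potential and the nonlinear coefficient are Baire generic short range functions.
After subtraction of a free wave, every solution approaches the set of breathers with at most two frequencies. The convergence holds in $l^q$ for all $q>2$, and in $l^2$ when $d\geq 5$ and the coefficients decay somewhat faster.
In particular, at no amplitude is there a localized solution with three or more independent frequencies, or a localized chaotic motion.
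No spectral hypothesis and no Fermi Golden Rule is assumed.
\end{abstract}

\section{Introduction}

The subject of this paper is the discrete nonlinear Schr\"odinger equation (DNLS)
\begin{align}\label{eq}
\im\partial_t u=Hu+a(x)\beta(|u|^2)u,\qquad u:\R\times\Z^d\to\C,\quad d\geq2.
\end{align}
Here $H=-\Delta+V$, $(\Delta u)(x)=\sum_{|y-x|=1}(u(y)-u(x))$, the functions $V$ and $a$ are real and bounded, and
\begin{align*}
\beta(s)=\beta_1s+\dots+\beta_ks^k\qquad(k\geq1,\ \beta_j\in\R,\ \beta_k\neq0)
\end{align*}
is fixed throughout.

\begin{remark}
Equation \eqref{eq} is an ordinary differential equation in $l^2=l^2(\Z^d)$ which conserves the norm. By a solution we always mean an $l^2$ solution; it exists for all $t\in\R$. The spectrum of $-\Delta$ is the band $[0,4d]$, and we write $J:=(0,4d)$.
\end{remark}

DNLS is a basic model for the localization of energy in lattices \cite{FW}. Since the band is bounded, a periodic motion can have all its harmonics outside the band, and then it emits no waves. This is the origin of discrete breathers \cite{MA}. The gauge symmetry of DNLS allows one more frequency \cite{JA,BV}. The general expectation is that nothing more complicated survives: Aubry and Kopidakis \cite{AK}, for example, predict that a quasi-periodic excitation of a generic lattice radiates until it becomes periodic or disappears. This is the lattice form of the soliton resolution conjecture, and of Komech's conjecture on the global attractors of generic Hamiltonian equations with symmetry \cite{KKop}.

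For small solutions, with $d=1$, $a\equiv1$ and $\beta(s)=O(s^3)$, the picture depends on the eigenvalues of $H$. For $V=0$ they scatter \cite{SK}. With one eigenvalue they split into a standing wave and a free wave \cite{CT,KPS}. With two eigenvalues $e_1,e_2$, Maeda found a dichotomy. If the progression $e_1+(e_2-e_1)\Z$ misses the band, solutions with two frequencies exist and are the possible final states \cite{M1}. If it meets the interior of the band, and a Fermi Golden Rule condition holds, a single standing wave is selected \cite{M2}. In \cite{M2}, which is our starting point, it is also conjectured that quasi-periodic solutions with three modes do not exist. Away from the origin there are asymptotic stability results near particular solitons and breathers \cite{Kop,Ba,MY}.

Much less is known for arbitrary data. For continuous Schr\"odinger equations, Tao \cite{T1,T2} and Liu--Soffer \cite{LS} (see also \cite{So}) split bounded solutions into a free wave and a compact or weakly localized part, but do not identify the latter. Komech and Komech \cite{KK1,KK2} identified the attractor of a Klein--Gordon field coupled to finitely many oscillators, and Comech \cite{Co} treated one oscillator in discrete space and time. In those works the frequencies of a limit trajectory are confined to a bounded gap, and the Titchmarsh convolution theorem applies. For \eqref{eq} the complement of the band is unbounded on both sides, and limit trajectories may have infinitely many harmonics. We know of no earlier classification of the final states of large solutions of a nonintegrable lattice Schr\"odinger equation.

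We prove such a classification for generic $(V,a)$. To see what to expect, insert a function with frequencies $\omega,\omega'$ into $|u|^2u$. The frequency $2\omega-\omega'$ appears. Hence the set of frequencies of a solution which does not radiate ought to be invariant under reflection in each of its points, and ought to miss $J$. Such a set is a point or an arithmetic progression. This suggests the following definition.

\begin{definition}
A solution of \eqref{eq} is a \emph{breather} if
\begin{align}\label{breather}
u(t)=e^{-\im\omega t}U(\nu t),\qquad (\omega+\nu\Z)\cap J=\emptyset,
\end{align}
where $\omega\in\R$, $\nu\geq0$ and $U:\R/2\pi\Z\to l^2$. Thus either $\nu=0$ and $u$ is a standing wave (possibly zero), or $\nu\geq4d$. For $p=(V,a)$, let $\cB(p)\subset l^2$ be the set of initial values of breathers.
\end{definition}

The following notation is used in the statements and proofs.
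\begin{itemize}
\item $\jp x=(1+|x|^2)^{1/2}$, $|x|_1=\sum|x_j|$, and $\e_1,\dots,\e_d$ is the standard basis. We write $x=(x_1,x')$, and $\Delta'$ is the Laplacian in $x'$. The norm and the complex inner product of $l^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$.
\item $u_x$ is the function $t\mapsto u(t,x)$, and $(\tau_yu)_x=u_{x+y}$.
\item $D=\im\partial_t$, $f(z)=\beta(|z|^2)z$ and $F=Vu+af(u)$. Thus \eqref{eq} reads $(D+\Delta)u=F$.
\item $\hat u(\xi)=\sum_xu(x)e^{-\im x\cdot\xi}$. The symbol of $-\Delta$ is $\lambda(\xi)=\sum_j(2-2\cos\xi_j)$, and $Z=\{0,\pi\}^d$ is its set of critical points.
\item We fix $\sigma>1$, any weight $\rho(x)\geq\jp x^\sigma$, a finite (possibly empty) set $\Lambda\subset\Z^d$ and $p_\Lambda:\Lambda\to\R^2$. The space of coefficients is
\begin{align*}
\cP_\rho:=\Big\{p=(V,a):\Z^d\to\R^2\ \Big|\ p|_\Lambda=p_\Lambda,\ \lim_{|x|\to\infty}\rho(x)|p(x)|=0\Big\}.
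\end{align*}
It is complete for the distance $\sup_x\rho(x)|p(x)-p'(x)|$, and finitely supported $p$ are dense in it.
\end{itemize}

We can now state the main theorem.

\begin{theorem}\label{thm:1}
Let $d\geq2$. There is a dense $G_\delta$ set $\cP_\rho^*\subset\cP_\rho$ with the following property. For every $p\in\cP_\rho^*$ and every solution $u$ of \eqref{eq}, there are $\eta_+\in l^2$ and a bounded map $\phi:[0,\infty)\to\cB(p)$ such that
\begin{align}\label{resolution}
u(t)=\phi(t)+e^{\im t\Delta}\eta_++r(t)
\end{align}
and, for all $2<q\leq\infty$,
\begin{align}\label{error}
\lim_{t\to\infty}\Big(\|r(t)\|_{l^q}+\sum_{j=1}^d\|(\tau_{\e_j}-\tau_{-\e_j})r(t)\|\Big)=0.
\end{align}
If $d\geq5$ and $\sigma>2$, then $\|r(t)\|\to0$.
\end{theorem}

\begin{remark}
There is no restriction on the size of $u(0)$, on the signs of $V$ and $a$, or on the eigenvalues and threshold resonances of $H$. Since $\Lambda$ and $\rho$ are arbitrary, \eqref{eq} may coincide with the usual focusing or defocusing cubic DNLS, with any potential, on as large a box as we like. Only a tail outside the box has to be generic, and it may be as small and decay as fast as we like. Some genericity is necessary, as is seen by taking $a=0$ and $H$ with three rationally independent eigenvalues.
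\end{remark}

We call a solution \emph{nonradiating} if $e^{-\im t\Delta}u(t)\rightharpoonup0$ in $l^2$ both as $t\to\infty$ and as $t\to-\infty$. Theorem \ref{thm:1} rests on the following rigidity theorem.

\begin{theorem}\label{thm:2}
For $p\in\cP_\rho^*$, every nonradiating solution is a breather. In particular, every solution whose orbit $\{u(t)\mid t\in\R\}$ is precompact in $l^2$ is a breather, and every Borel probability measure on $l^2$ which is invariant under \eqref{eq} is carried by $\cB(p)$.
\end{theorem}

Quasi-periodic and almost periodic $l^2$-valued solutions have precompact orbits. So Theorem \ref{thm:2} establishes, for \eqref{eq} and at all amplitudes, the analogue of the conjecture in \cite{M2}.

For local convergence in dimension three and higher, the nonlinearity need not decay. Let $\cP_\infty:=l^2(\Z^d;\R)\times[-1,1]^{\Z^d}$, with the product topology on the second factor.

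\begin{theorem}\label{thm:3}
Let $d\geq3$. For all $p$ in a dense $G_\delta$ subset of $\cP_\infty$, the conclusions of Theorem \ref{thm:2} hold, and for every solution $u$ all weak limit points of $u(t)$ as $t\to\infty$ lie in $\cB(p)$.
\end{theorem}

\begin{remark}
Breathers cannot be replaced by standing waves in these theorems. For a nonempty open set of $p\in\cP_\rho$ there are breathers which are not standing waves; see the appendix.
\end{remark}

\begin{remark}
Our results have the following limits. The proof needs two lattice directions and approximates $p$ by finitely supported coefficients. It covers neither $d=1$ nor the particular coefficient $a\equiv1$, so it does not contain the results of \cite{M1,M2}. The generic set is not explicit. As in \cite{KK1,KK2,Co}, we prove attraction to a set, and do not prove that the parameters of $\phi(t)$ converge. Finally, \eqref{error} alone does not exclude that $r(t)$ keeps some mass at the wave numbers $Z$, where the group velocity vanishes.
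\end{remark}

Let us describe the proof of Theorem \ref{thm:2}. The mechanism, loss of energy through harmonics in the continuous spectrum, is the one identified by Sigal \cite{Si}. It is usually made rigorous by expanding around a known solution. We have no such solution, and we cannot estimate how a nonradiating solution depends on $p$. So we never compare two solutions. Instead, we compare two continuations of one solution.

Let $p$ be finitely supported and $u$ nonradiating. Solving the free equation sideways, starting from the values of $u$ for $x_1\gg1$ or for $x_2\gg1$, gives two free solutions $w^1,w^2$ on all of $\Z^d$. By a Rellich type theorem, neither has a frequency in $J$. Now add a linear or nonlinear defect of strength $\varepsilon$ at a distant site. Whatever the new nonradiating solution is, near the defect its two continuations differ by $\varepsilon$ times an explicit local expression. Hence, if a polynomial $Q$ is such that neither $Q(w^1)$ nor $Q(w^2)$ has a frequency in $J$, then a certain derivative of $Q$ has the same property in the limit $\varepsilon\to0$. Analyticity in the space variable carries the new identity from distant sites to every site, and Baire's theorem lets us repeat the argument indefinitely. The identities so obtained justify the reflection heuristic above.

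Several tools are borrowed. The Rellich type theorem is a time dependent version of results of Shaban--Vainberg \cite{SV} and Isozaki--Morioka \cite{IM}. The use of generic continuity of a semicontinuous family of compact sets goes back to Fort \cite{Fo}. The passage to limit trajectories follows \cite{KK1,T2}, and the compactness argument uses the incoming/outgoing decomposition \cite{En,T1} and the double Duhamel formula as in \cite{T2}. We prove each of them in the form needed.

The plan of the paper is the following. Section \ref{sec:nonrad} contains elementary facts on nonradiating solutions and frequencies. Section \ref{sec:rigidity} is the rigidity argument. In section \ref{sec:dispersion} we prove the linear estimates and the compactness statement. The three theorems are proved in section \ref{sec:main}. Section \ref{sec:tech} contains the proofs of Propositions \ref{prop:rellich}, \ref{prop:carlson} and \ref{prop:signal}, which are used in section \ref{sec:rigidity}.

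\section{Nonradiating solutions}\label{sec:nonrad}

\subsection{Asymptotic states}

For $M>0$, let $B_M$ be the closed ball of radius $M$ in $l^2$ with the weak topology. This is the topology of pointwise convergence, and it is compact and metrizable. We identify a solution with its initial value and write $(p,u)\in\cP_\rho\times B_M$.

Let $\cC$ be the algebra of smooth functions $\R\to\C$ which are bounded together with all their derivatives. We say that $v_n\to v$ in $\cC$ if, for each $m\geq0$, $D^mv_n$ is uniformly bounded and converges locally uniformly to $D^mv$. Products, conjugation and $D$ respect this convergence.

\begin{lemma}\label{lem:flow}
Let $(p,u)\in\cP_\rho\times B_M$. Then $u$ and $\bar u$ extend to bounded holomorphic $l^2$-valued functions on a strip around $\R$, and
\begin{align}\label{cauchy}
\|D^mu(t)\|\leq C^{m+1}m!,\qquad|D^mF_y(t)|\leq|p(y)|\,C^{m+1}m!,
\end{align}
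where $C$ depends only on $M$ and on a bound for $\sup|p|$. If $(p_n,u_n)\to(p,u)$, then $u_{n,x}\to u_x$ in $\cC$ for every $x$.
\end{lemma}

\begin{proof}
The pair $(u,\bar u)$ solves a polynomial differential equation in $l^2\times l^2$, and $\|u(t)\|\leq M$ for real $t$. The local existence theorem in complex time gives the extension, and Cauchy's inequalities give \eqref{cauchy}. By the Arzel\`a--Ascoli theorem, each subsequence of $u_n$ has a further subsequence which converges in $\cC$ at every site. The limit is bounded in $l^2$ and solves \eqref{eq} with coefficients $p$ and initial value $u(0)$. So it equals $u$.
\end{proof}

\begin{lemma}\label{lem:states}
The weak limits $u_\pm=\text{\rm w-}\lim_{t\to\pm\infty}e^{-\im t\Delta}u(t)$ exist and define continuous maps $\cP_\rho\times B_M\to B_M$. Consequently
\begin{align*}
\Gamma:=\{(p,u)\in\cP_\rho\times B_M\mid u\text{ is nonradiating}\}
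\end{align*}
is closed. If $t_n\to\infty$ and $u(t_n)\rightharpoonup b(0)$, then the solution $b$ is nonradiating.
\end{lemma}

\begin{proof}
Let $\hat\psi\in C_c^\infty(\T^d\setminus Z)$; such $\psi$ are dense in $l^2$. Integration by parts shows that, for small $c>0$, $e^{\im t\Delta}\psi$ decays faster than any power of $t$ in the region $|x|\leq c|t|$. Hence $\|\jp x^{-\sigma}e^{\im t\Delta}\psi\|\leq C\jp t^{-\sigma}$. Also $\|\jp x^\sigma F(t)\|\leq C$, uniformly for $(p,u)$ in bounded sets. Therefore
\begin{align}\label{cook}
\Big|\frac{d}{dt}(e^{-\im t\Delta}u(t),\psi)\Big|=|(F(t),e^{\im t\Delta}\psi)|\leq C\jp t^{-\sigma}.
\end{align}
Thus $(u_\pm,\psi)$ exists as a locally uniform limit of continuous functions of $(p,u)$. This proves the first two assertions. The asymptotic states of $u(t_n+\cdot)$ are $e^{\im t_n\Delta}u_\pm$, which tend weakly to $0$. By continuity, $b_\pm=0$.
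\end{proof}

\subsection{Frequencies}

For $v\in\cC$, let $\spec(v)$ be the support of the distribution $\tilde v(\omega)=\int e^{\im\omega t}v(t)\,dt$. For $\chi\in C_c^\infty(\R)$ we have $\chi(D)v=\check\chi*v$, where $\check\chi(t)=\frac1{2\pi}\int e^{-\im\omega t}\chi(\omega)\,d\omega$. An open set $I$ misses $\spec(v)$ if and only if $(\chi(D)v)(0)=0$ for all $\chi\in C_c^\infty(I)$. By dominated convergence,
\begin{align}\label{lsc}
v_n\to v\text{ in }\cC,\quad I\cap\spec(v)\neq\emptyset\quad\Longrightarrow\quad I\cap\spec(v_n)\neq\emptyset\text{ for large }n.
\end{align}
We call $v$ \emph{gapped} if $\spec(v)\cap J=\emptyset$. The gapped functions form a vector space which is closed under convergence in $\cC$.

\begin{lemma}\label{lem:poly}
Let $v_s$ be a polynomial in $s\in\R^l$ with coefficients in $\cC$. Suppose that each of the open sets $I_1,\dots,I_m$ meets the spectrum of some coefficient. Then there is $s$ such that all of them meet $\spec(v_s)$.
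\end{lemma}

\begin{proof}
There are $\chi_i\in C_c^\infty(I_i)$ for which the polynomials $s\mapsto(\chi_i(D)v_s)(0)$ are nonzero. Choose a point where their product does not vanish.
\end{proof}

For $A\subset\R$ put $RA:=\{2\omega-\omega'\mid\omega,\omega'\in A\}\supset A$. We call $A$ \emph{nonresonant} if $R^mA\cap J=\emptyset$ for all $m\geq0$. We say that $B$ \emph{$\delta$-approximates} $A$ if every point of $A$ is at distance less than $\delta$ from $B$. In that case $R^mB$ $(3^m\delta)$-approximates $R^mA$.

\begin{lemma}\label{lem:nonres}
\begin{enumerate}
\item[\rm(i)] $A$ is nonresonant if and only if it lies in a set $\omega+\nu\Z$, $\nu\geq0$, which misses $J$.
\item[\rm(ii)] If every finite subset of $A$ is, for every $\delta>0$, $\delta$-approximated by a nonresonant set, then $A$ is nonresonant.
\item[\rm(iii)] A solution $u$ is a breather if and only if $\bigcup_x\spec(u_x)$ is nonresonant. The set of pairs $(p,u)\in\cP_\rho\times B_M$ with $u$ a breather is closed.
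\end{enumerate}
\end{lemma}

\begin{proof}
(i) The condition is sufficient, because $\omega+\nu\Z$ is invariant under $R$. Conversely, let $A$ be nonresonant. The closure $A_\infty$ of $\bigcup_mR^mA$ is invariant under $R$ and misses $J$. If it has at most one point, we take $\nu=0$. Otherwise it is unbounded on both sides, so $J$ lies in a bounded component $(\omega,\omega+\nu)$ of its complement. The reflections in $\omega$ and $\omega+\nu$ preserve $A_\infty$, and their compositions map this component onto all the components of $\R\setminus(\omega+\nu\Z)$. Hence $A_\infty\subset\omega+\nu\Z$.

(ii) A point of $R^mA$ belongs to $R^mA_0$ for some finite $A_0\subset A$, and $J$ is open.

(iii) If a bounded function $v$ has spectrum in $\omega+\nu\Z$, then $\tilde v$ is a locally finite sum of Dirac masses. So $e^{\im\omega t}v(t)$ has period $2\pi/\nu$, or is constant if $\nu=0$. The converse is clear, and the first claim follows from (i). The second follows from Lemma \ref{lem:flow}, \eqref{lsc} and (ii).
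\end{proof}

\section{Rigidity argument}\label{sec:rigidity}

In this section we fix $M$ and assume in addition that
\begin{align}\label{fast}
\rho(x)\geq e^{|x|^2}.
\end{align}
This assumption is removed in section \ref{sec:main}.

\subsection{Continuation from a half space}

The operator $\Delta+\omega$ has fundamental solutions which are supported in cones and are polynomials in $\omega$. Put $G^1_x=0$ for $x_1\geq0$ and
\begin{align}\label{defG}
G^1_{(-n,\cdot)}(\omega):=\prod_{l=1}^{n-1}\Big(2-\Delta'-\omega-2\cos\frac{l\pi}{n}\Big)\delta_0,\qquad n\geq1.
\end{align}
Define $G^2$ by exchanging $x_1$ and $x_2$, and set
\begin{align*}
K:=G^1-G^2,\qquad h(x):=x_1+x_2.
\end{align*}

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item[\rm(i)] $(\Delta+\omega)G^j(\omega)=\delta_0$. Each $G^j_x$ is a real polynomial of degree at most $|x_j|$, and the moduli of its coefficients have sum at most $(4d+1)^{|x_j|}$.
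\item[\rm(ii)] $G^1_x=0$ unless $x_1\leq-1-|x'|_1$. In particular $G^1_x=G^2_x=K_x=0$ if $h(x)\geq0$.
\item[\rm(iii)] If $x_1\leq-1-|x'|_1$, then $K_x=G^1_x$, and $K_x(\omega)\neq0$ for $\omega\in\R\setminus J$. Moreover $K_{-\e_1}=1$ and $K_{-2\e_1}=2d-\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials $P_n(\alpha)=\prod_{l=1}^{n-1}(\alpha-2\cos\frac{l\pi}n)$ satisfy $P_n(2\cos\theta)=\sin n\theta/\sin\theta$. So $P_{n+1}+P_{n-1}=\alpha P_n$, with $P_0=0$ and $P_1=1$. This is the equation in (i). The factors in \eqref{defG} are $c_l-S$, where $c_l=2d-\omega-2\cos\frac{l\pi}n$ and $S$ is the adjacency operator of $\Z^{d-1}$. This gives the rest of (i), (ii) and the two explicit values. The supporting cones of $G^1$ and $G^2$ are disjoint, so $K=G^1$ on the first one.

If $\omega\notin J$, the numbers $c_l$ are nonzero and have a common sign. The number $(S^m\delta_0)(x')$ is nonnegative, vanishes unless $m\equiv|x'|_1\pmod 2$, and is positive for $m=|x'|_1$. So when \eqref{defG} is expanded in powers of $S$ and evaluated at a point with $|x'|_1\leq n-1$, all nonzero terms have the same sign, and there is at least one.
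\end{proof}

For $(p,u)\in\cP_\rho\times B_M$ and $j=1,2$, define
\begin{align*}
w^j=w^j(p,u):=u-G^j*F,\qquad(G^j*F)_x:=\sum_yG^j_{x-y}(D)F_y.
\end{align*}
By \eqref{cauchy} and Lemma \ref{lem:G} (i),
\begin{align}\label{tail}
\sup_t|D^mG^j_{x-y}(D)F_y(t)|\leq C_{x,m}\,e^{|y|^2/2}|p(y)|,
\end{align}
uniformly for $(p,u)$ in bounded sets. In view of \eqref{fast} the series converges. By Lemma \ref{lem:flow}, $w^j_x\in\cC$ depends continuously on $(p,u)$. Furthermore
\begin{align}\label{difference}
(D+\Delta)w^j=0,\qquad w^2-w^1=K*F.
\end{align}
If $p$ is finitely supported, then $w^j_x=u_x$ for large $x_j$, so $w^j$ is the continuation of $u$ from a half space as a free solution.

The next two propositions are proved in sections \ref{sec:rellich} and \ref{sec:carlson}.

\begin{proposition}[Rellich type theorem]\label{prop:rellich}
If $(p,u)\in\Gamma$ and $p$ is finitely supported, then $w^j_x$ is gapped for all $x\in\Z^d$ and $j=1,2$.
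\end{proposition}

An \emph{observable} is a complex polynomial $Q$ in finitely many of the variables $D^mw_x$ and $\overline{D^mw_x}$, where $m\geq0$ and $x\in\Z^d$. For any family $w=(w_x)$ in $\cC$ it gives a function $Q(w)\in\cC$.

\begin{proposition}[Propagation of identities]\label{prop:carlson}
Let $(p,u)\in\Gamma$ with $p$ finitely supported. Let $Q$ be an observable, $y\in\Z^d$, $j\in\{1,2\}$, and let $L>0$ be an even integer. If $Q(\tau_{y+nL\e_j}w^j)$ is gapped for all large $n$, then $Q(\tau_yw^j)$ is gapped.
\end{proposition}

\subsection{Persistent solutions}

Let $\{O_i\}$ be a countable base of the topology of $B_M$, and let $C_i$ be the set of $p$ such that $(p,u)\in\Gamma$ for some $u\in\overline{O_i}$. It is closed, because $\Gamma$ is closed and $\overline{O_i}$ is compact. By Baire's theorem,
\begin{align*}
\cR_M:=\cP_\rho\setminus\bigcup_i\partial C_i
\end{align*}
is a dense $G_\delta$ set. We define $\Gamma_*\subset\Gamma$ to be the closure of $\Gamma\cap(\cR_M\times B_M)$.

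\begin{lemma}\label{lem:persist}
Let $\mathcal O\subset\cP_\rho\times B_M$ be an open set which meets $\Gamma_*$. Then $\mathcal O$ contains a product $\mathcal U\times Y$, with $\mathcal U$ open and nonempty and $Y$ compact, such that for every $p\in\mathcal U$ there is $u\in Y$ with $(p,u)\in\Gamma_*$. In particular, the pairs in $\Gamma_*$ with finitely supported $p$ are dense in $\Gamma_*$.
\end{lemma}

\begin{proof}
The set $\mathcal O$ contains some $(p_0,u_0)\in\Gamma$ with $p_0\in\cR_M$. Choose an open $\mathcal U_0\ni p_0$ and $O_i\ni u_0$ with $\mathcal U_0\times\overline{O_i}\subset\mathcal O$. Since $p_0\in C_i\setminus\partial C_i$, the set $\mathcal U=\mathcal U_0\cap\operatorname{int}C_i$ is nonempty. Put $Y=\overline{O_i}$. Any $p\in\mathcal U$ is a limit of points $p_n\in\mathcal U\cap\cR_M$, and there are $u_n\in Y$ with $(p_n,u_n)\in\Gamma$. Take for $u$ a limit point of $u_n$.
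\end{proof}

\subsection{Generation of identities}

\begin{definition}
$\cI$ is the set of observables $Q$ such that $Q(\tau_yw^j(p,u))$ is gapped for all $(p,u)\in\Gamma_*$, $y\in\Z^d$ and $j=1,2$.
\end{definition}

The set $\cI$ is a vector space and is invariant under translations. By Proposition \ref{prop:rellich}, Lemma \ref{lem:persist} and continuity, it contains the observable $w_0$.

Let $g$ be either the identity map of $\C$ or $f$. For $y\in\Z^d$ and $s\in\R$ we define
\begin{align*}
(S^g_{y,s}w)_x:=w_x+sK_{x-y}(D)g(w_y),\qquad
\partial_gQ:=\frac{d}{ds}\Big|_{s=0}Q\circ S^g_{0,s}.
\end{align*}
If $Q$ is an observable, so are $Q\circ S^g_{y,s}$ and $\partial_gQ$. The following proposition is the central step of the paper.

\begin{proposition}\label{prop:key}
If $Q\in\cI$, then $\partial_gQ\in\cI$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $y$, $j$ and $\chi\in C_c^\infty(J)$ such that the continuous function
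\begin{align*}
\Phi(p,u):=\big(\chi(D)[(\partial_gQ)(\tau_yw^j(p,u))]\big)(0)
\end{align*}
does not vanish identically on $\Gamma_*$. Take $\mathcal U\times Y\subset\{\Phi\neq0\}$ as in Lemma \ref{lem:persist}, and choose a finitely supported $p_0\in\mathcal U$.

Let $b\geq0$ be such that $Q$ involves only sites with $|h(x)|\leq b$. Fix an even $L>b$ and put $y_n=y+nL\e_j$. Choose $n_0\geq1$ so that
\begin{align}\label{far}
h(y_{n_0})-b>h(z)\quad\text{for all }z\in\Lambda\cup\supp p_0.
\end{align}
For $0<\varepsilon<1$, let $\varepsilon_n=\varepsilon^n/\rho(y_n)$. Define $p_\varepsilon\in\cP_\rho$ by adding $\sum_{n\geq n_0}\varepsilon_n\delta_{y_n}$ to the component $V$ of $p_0$ if $g$ is the identity, and to the component $a$ if $g=f$. Then $p_\varepsilon\to p_0$ as $\varepsilon\to0$. For small $\varepsilon$ there is thus $u_\varepsilon\in Y$ with $(p_\varepsilon,u_\varepsilon)\in\Gamma_*$. Along a sequence $\varepsilon\to0$ we have $u_\varepsilon\to u_0\in Y$, and $(p_0,u_0)\in\Gamma_*$. Write $w^i_\varepsilon=w^i(p_\varepsilon,u_\varepsilon)$, also for $\varepsilon=0$.

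Fix $n\geq n_0$ and $x$ with $|h(x)|\leq b$. By \eqref{far} and Lemma \ref{lem:G} (ii),
\begin{align}\label{common}
(w^1_0)_{y_n+x}=(w^2_0)_{y_n+x}=(u_0)_{y_n+x}.
\end{align}
For the same reason the sites of $\supp p_0$ do not contribute to $K*F$ at $y_n+x$. Neither do the sites $y_m$ with $m<n$, since $h(y_n+x-y_m)\geq L-b>0$. Hence \eqref{difference} gives the exact formula
\begin{align*}
(w^2_\varepsilon-w^1_\varepsilon)_{y_n+x}=\varepsilon_nK_x(D)g\big((u_\varepsilon)_{y_n}\big)+\sum_{m>n}\varepsilon_mK_{y_n+x-y_m}(D)g\big((u_\varepsilon)_{y_m}\big).
\end{align*}
By \eqref{tail} and \eqref{fast}, the last sum and each of its derivatives are $O(\varepsilon^{n+1})$, uniformly in $t$. As $n$ is fixed, it follows that
\begin{align*}
\varepsilon_n^{-1}(w^2_\varepsilon-w^1_\varepsilon)_{y_n+x}\to K_x(D)g\big((u_0)_{y_n}\big)\quad\text{in }\cC.
\end{align*}
Since $Q$ is a polynomial, this and \eqref{common} yield
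\begin{align*}
\frac{Q(\tau_{y_n}w^2_\varepsilon)-Q(\tau_{y_n}w^1_\varepsilon)}{\varepsilon_n}\to(\partial_gQ)(\tau_{y_n}w^j_0)\quad\text{in }\cC.
\end{align*}
The left side is gapped because $Q\in\cI$. So the right side is gapped, for every $n\geq n_0$. By Proposition \ref{prop:carlson}, $(\partial_gQ)(\tau_yw^j_0)$ is gapped. Thus $\Phi(p_0,u_0)=0$, which contradicts $(p_0,u_0)\in\mathcal U\times Y$.
\end{proof}

Let $N(v):=|v|^{2k}v$. Let $\cM$ be the set of maps $\cC\to\cC$ which are finite compositions of $N$ and of operators $P(D)$ with $P$ a real polynomial. It contains the identity. Each $q\in\cM$ is a homogeneous polynomial in the derivatives of $v$ and $\bar v$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item[\rm(i)] If $Q\in\cI$, then all coefficients of the polynomial $s\mapsto Q\circ S^g_{y,s}$, and hence all its values, belong to $\cI$.
\item[\rm(ii)] $q(w_0)\in\cI$ for every $q\in\cM$.
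\end{enumerate}
\end{lemma}

\begin{proof}
(i) By translation we may take $y=0$. Since $K_0=0$, the map $S^g_{0,s}$ does not change $w_0$, so these maps form a one-parameter group. The coefficient of $s^m$ is therefore $\partial_g^mQ/m!$, and Proposition \ref{prop:key} applies.

(ii) Let $\cI_0$ be the space of polynomials $q$ in the derivatives of $v$ and $\bar v$ such that $q(w_0)\in\cI$. It contains $q(v)=v$. It suffices to show that if $q\in\cI_0$ is homogeneous, then $q\circ N$ and $q\circ P(D)$ belong to $\cI_0$.

First let $q\in\cI_0$ have degree at most $l$, and let $q_l$ be its homogeneous part of degree $l$. By Lemma \ref{lem:G} (iii), the composition of $q(w_{-\e_1})$ with $S^g_{0,s}$ is $q(w_{-\e_1}+sg(w_0))$. The coefficient of $s^l$ is $q_l(g(w_0))$. Hence
\begin{align}\label{top}
q_l\in\cI_0,\qquad q_l\circ f\in\cI_0.
\end{align}
Now let $q\in\cI_0$ be homogeneous of degree $l$. Then $q\circ f\in\cI_0$ has degree at most $(2k+1)l$, and its part of that degree is $\beta_k^l\,q\circ N$. By \eqref{top}, $q\circ N\in\cI_0$.

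Next, composing $q(w_{-2\e_1})$ with $S^{\rm id}_{-\e_1,c}$ shows that $q(w_{-2\e_1}+cw_{-\e_1})\in\cI$ for all $c\in\R$. Compose this with $S^{\rm id}_{0,s}$ and take the coefficient of $s^l$. We get $q((2d+c-D)w_0)\in\cI$. By iteration, $q\circ P(D)\in\cI_0$ whenever all roots of the real polynomial $P$ are real. Such $P$ contain a nonempty open subset of the real polynomials of degree at most $n$, and $q\circ P(D)$ depends polynomially on the coefficients of $P$. As $\cI_0$ is a vector space, $q\circ P(D)\in\cI_0$ for all real $P$.
\end{proof}

\subsection{Periodicity}

We call $v\in\cC$ \emph{silent} if $q(v)$ is gapped for every $q\in\cM$. The following statement about one function of one variable is proved in section \ref{sec:signal}.

\begin{proposition}\label{prop:signal}
If $v$ is silent and extends to a bounded holomorphic function on a strip around $\R$, then $\spec(v)$ is nonresonant.
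\end{proposition}

\begin{proposition}\label{prop:rigid}
If $(p,u)\in\Gamma_*$, then $u$ is a breather.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:persist} and \ref{lem:nonres} (iii), we may assume that $p$ is finitely supported. Let $w=w^1(p,u)$. We claim that $\bigcup_x\spec(w_x)$ is nonresonant.

Take finitely many frequencies $\omega_i\in\spec(w_{y_i})$, $1\leq i\leq m$. They lie outside $J$ by Proposition \ref{prop:rellich}. By Lemma \ref{lem:G} (iii), if $z=-n\e_1$ with $n$ large, then $K_{z-y_i}(\omega_i)\neq0$ for all $i$. For $s\in\R^m$ put
\begin{align*}
v_s:=\big(S^{\rm id}_{y_1,s_1}\cdots S^{\rm id}_{y_m,s_m}w\big)_z.
\end{align*}
By Lemma \ref{lem:algebra}, $v_s$ is silent. It is a finite linear combination of derivatives of the $u_x$ and $F_x$, so it is bounded and holomorphic on a strip. Hence $\spec(v_s)$ is nonresonant for every $s$. On the other hand $v_s$ is a polynomial in $s$. The coefficient of the monomial $s_i$ is $K_{z-y_i}(D)w_{y_i}$, whose spectrum contains $\omega_i$. By Lemma \ref{lem:poly}, for each $\delta>0$ some $\spec(v_s)$ $\delta$-approximates $\{\omega_1,\dots,\omega_m\}$. The claim follows from Lemma \ref{lem:nonres} (ii).

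Thus all $w_x$ have spectrum in one set $\omega+\nu\Z$ which misses $J$, and so do all $u_x$ with $x_1$ large. The functions in $\cC$ with spectrum in this set are those of the form $e^{-\im\omega t}U(\nu t)$ with $U$ smooth and $2\pi$-periodic. They form a vector space which is stable under $D$ and $f$. Equation \eqref{eq} can be written as
\begin{align*}
u_{x-\e_1}=(2d-D+V(x))u_x+a(x)f(u_x)-u_{x+\e_1}-\sum_{j\geq2}(u_{x+\e_j}+u_{x-\e_j}).
\end{align*}
By downward induction on $x_1$, every $u_x$ has spectrum in $\omega+\nu\Z$.
\end{proof}

\section{Dispersion}\label{sec:dispersion}

In this section $p\in\cP_\rho$ is arbitrary and \eqref{fast} is not assumed.

\subsection{Linear estimates}

\begin{lemma}[Incoming and outgoing waves]\label{lem:inout}
Fix $j$ and a sign. Let $\mathsf m$ be the Fourier multiplier with symbol $m\in C_c^\infty(\{\xi\in\T^d\mid\pm\sin\xi_j>0\})$, and let $\Pi$ be multiplication by the indicator function of $\{\pm x_j\geq0\}$. Then for $s\geq0$, in operator norm,
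\begin{align*}
\|\Pi\mathsf me^{-\im s\Delta}\jp x^{-\sigma}\|+\|(1-\Pi)\mathsf me^{\im s\Delta}\jp x^{-\sigma}\|\leq C\jp s^{-\sigma}.
\end{align*}
\end{lemma}

\begin{proof}
We treat the second term with the sign $+$ and $s\geq1$; the other cases are symmetric or trivial. The kernel of $\mathsf me^{\im s\Delta}$ is $(2\pi)^{-d}\int e^{\im(x-y)\cdot\xi-\im s\lambda(\xi)}m(\xi)\,d\xi$. Let $\sin\xi_j\geq c>0$ on $\supp m$. If $x_j<0$ and $|y|\leq cs$, the gradient of the phase has length at least $\max(cs,|x|-Cs)$. Integration by parts then bounds the kernel by any negative power of $s+|x|$. For $|y|>cs$, the weight supplies the factor $s^{-\sigma}$.
\end{proof}

\begin{lemma}[Local decay]\label{lem:decay}
If $d\geq5$ and $\sigma>2$, there is $\gamma>2$ such that $\|\jp x^{-\sigma}e^{\im s\Delta}\jp x^{-\sigma}\|\leq C\jp s^{-\gamma}$ for $s\geq0$.
\end{lemma}

\begin{proof}
The kernel of $e^{\im s\Delta}$ is a product of $d$ one-dimensional oscillatory integrals with phases $(x_j-y_j)\theta+2s\cos\theta$. For $|x|,|y|\leq s/2$, the stationary points satisfy $|\sin\theta|\leq1/2$ and are uniformly nondegenerate. So the kernel is $O(s^{-d/2})$ there. Using the weights in the remaining region, we obtain the decay rate $d/2$ for any weight exponent $\sigma_0>d/2$. This settles the case $\sigma>d/2$. Otherwise, interpolation with the unweighted bound gives $\gamma=\sigma d/(2\sigma_0)$, and we take $\sigma_0$ close to $d/2$.
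\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:compact}
Let $u$ be a solution and $v(t):=u(t)-e^{\im t\Delta}u_+$. Suppose that $t_n\to\infty$ and $u(t_n)\rightharpoonup b(0)$. Then $\hat v(t_n)\to\hat b(0)$ in $L^2(\T^d\setminus O)$ for every open neighborhood $O$ of $Z$. If $d\geq5$ and $\sigma>2$, then $v(t_n)\to b(0)$ in $l^2$.
\end{proposition}

\begin{proof}
By Duhamel's formula, with weakly convergent integrals,
\begin{align}
v(t)&=\im\int_0^\infty e^{-\im s\Delta}F(t+s)\,ds,\label{future}\\
v(t)&=e^{\im t\Delta}(u_--u_+)-\im\int_0^\infty e^{\im s\Delta}F(t-s)\,ds.\label{past}
\end{align}
By Lemma \ref{lem:states}, $b$ is nonradiating. So the same formulas hold for $b(0)$, with $t=0$, with $F_b=Vb+af(b)$ in place of $F$, and without the free term. Recall that $\jp x^\sigma F$ is bounded in $l^2$. Together with Lemma \ref{lem:flow}, this shows that $F(t_n+s)\to F_b(s)$ in $l^2$ for each $s$.

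Apply $\Pi\mathsf m$ to \eqref{future} and $(1-\Pi)\mathsf m$ to \eqref{past}. By Lemma \ref{lem:inout}, the integrands are $O(\jp s^{-\sigma})$ in $l^2$. By the same lemma and density, $(1-\Pi)\mathsf me^{\im t\Delta}\to0$ strongly. Dominated convergence gives $\mathsf mv(t_n)\to\mathsf mb(0)$ in $l^2$. The sets $\{\pm\sin\xi_j>0\}$ cover $\T^d\setminus Z$, so the first assertion follows by a partition of unity.

Let $d\geq5$ and $\sigma>2$. Pairing \eqref{future} with \eqref{past}, we get
\begin{align*}
\|v(t)\|^2=(e^{-\im t\Delta}v(t),u_--u_+)-\int_0^\infty\!\!\int_0^\infty\big(F(t+s),e^{\im(s+s')\Delta}F(t-s')\big)\,ds\,ds'.
\end{align*}
The first term tends to $0$ by the definition of $u_+$. By Lemma \ref{lem:decay} the integrand is $O(\jp{s+s'}^{-\gamma})$, which is integrable. So $\|v(t_n)\|^2$ converges to the corresponding expression for $b$, namely $\|b(0)\|^2$. Since $v(t_n)\rightharpoonup b(0)$, the convergence is strong.
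\end{proof}

\section{Proof of main theorems}\label{sec:main}

Let $\cP_\rho^*$ be the set of $p\in\cP_\rho$ for which every nonradiating solution is a breather. We first show that it is a dense $G_\delta$ set, for any weight $\rho\geq\jp x^\sigma$.

For $M\in\N$, consider the set of $(p,u)\in\cP_\rho\times B_M$ such that $u$ is nonradiating and is not a breather. By Lemmas \ref{lem:states} and \ref{lem:nonres} (iii), it is a difference of two closed sets in a metrizable space, hence an $F_\sigma$ set. Its projection to $\cP_\rho$ is an $F_\sigma$ set, because $B_M$ is compact. Taking the union over $M$, we see that $\cP^*_\rho$ is a $G_\delta$ set.

The weight $\rho'(x)=\rho(x)e^{|x|^2}$ satisfies \eqref{fast}. By Proposition \ref{prop:rigid}, $\cP^*_{\rho'}$ contains $\bigcap_{M\in\N}\cR_M$, so it is dense in $\cP_{\rho'}$. The inclusion $\cP_{\rho'}\subset\cP_\rho$ is continuous with dense range, and $\cP^*_{\rho'}\subset\cP^*_\rho$. Hence $\cP^*_\rho$ is dense.

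\begin{proof}[Proof of Theorem \ref{thm:1}]
Put $\eta_+=u_+$, and let $\Omega$ be the set of weak limit points of $u(t)$ as $t\to\infty$. It is nonempty and bounded, and $\Omega\subset\cB(p)$ by Lemma \ref{lem:states}. Let
\begin{align*}
\|r\|_*:=\sum_j\|(\tau_{\e_j}-\tau_{-\e_j})r\|=2(2\pi)^{-d/2}\sum_j\|\hat r\sin\xi_j\|_{L^2(\T^d)}.
\end{align*}
Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ converges weakly. So by Proposition \ref{prop:compact}, the $\|\cdot\|_*$-distance from $v(t)$ to $\Omega$ tends to $0$. Choose $\phi(t)\in\Omega$ such that $r(t)=v(t)-\phi(t)$ satisfies $\|r(t)\|_*\to0$. Then $\hat r(t)$ is bounded in $L^2$ and tends to $0$ in $L^2$ outside every neighborhood of $Z$. Hence $\|r(t)\|_{l^\infty}\leq\|\hat r(t)\|_{L^1}\to0$, and \eqref{error} follows by interpolation. If $d\geq5$ and $\sigma>2$, we argue in the same way with $\|\cdot\|$ in place of $\|\cdot\|_*$.
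\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The first assertion is the definition of $\cP^*_\rho$. For $\psi\in l^2$ we have $e^{\im t\Delta}\psi\rightharpoonup0$ as $|t|\to\infty$. If the orbit of $u$ is precompact, this gives $(u(t),e^{\im t\Delta}\psi)\to0$, so $u$ is nonradiating. Finally, given an invariant probability measure, Poincar\'e's recurrence theorem shows that almost every $u(0)$ is a limit point of $u(t)$ as $t\to\infty$. Such a solution is nonradiating by Lemma \ref{lem:states}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Lemmas \ref{lem:flow} and \ref{lem:nonres} use only bounded pointwise convergence of the coefficients, so they hold on $\cP_\infty$. In the proof of Lemma \ref{lem:states}, take instead $\hat\psi$ smooth and compactly supported in $\{\prod_j\cos\xi_j\neq0\}$, where the Hessian of $\lambda$ is nondegenerate. Then $\|e^{\im t\Delta}\psi\|_{l^\infty}\leq C\jp t^{-d/2}$ by stationary phase, while $\|F(t)\|_{l^1}\leq M\|V\|+C_M$. So \eqref{cook} holds with $d/2>1$ in place of $\sigma$, and Lemma \ref{lem:states} holds on $\cP_\infty$.

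As above, the set of $p\in\cP_\infty$ for which all nonradiating solutions are breathers is therefore a $G_\delta$ set. To see that it is dense, note that finitely supported pairs with $\sup|a|<1$ are dense in $\cP_\infty$. Each of them is a limit in $\cP_\rho$ of elements of $\cP^*_\rho$, where $\Lambda=\emptyset$ and $\rho=\jp x^\sigma e^{|x|^2}$. These elements eventually lie in $\cP_\infty$ and converge there. The conclusions now follow from Lemma \ref{lem:states} and the proof of Theorem \ref{thm:2}.
\end{proof}

\section{Proof of technical propositions}\label{sec:tech}

\subsection{Proof of the Rellich type theorem (Proposition \ref{prop:rellich})}\label{sec:rellich}

By symmetry we may take $j=1$. Since $u$ is nonradiating, Duhamel's formula gives
\begin{align}\label{norad}
\sum_ye^{-\im y\cdot\xi}\int_{-T}^Te^{\im t\lambda(\xi)}F_y(t)\,dt\rightharpoonup0\quad\text{in }L^2(\T^d)\text{ as }T\to\infty.
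\end{align}
The sum is finite. Let $\lambda'(\xi')$ be the symbol of $-\Delta'$. On the open set
\begin{align*}
\Theta:=\{(\omega,\xi')\in\R\times\T^{d-1}\mid0<\omega-\lambda'(\xi')<4\},
\end{align*}
define a smooth function $\theta$ with values in $(0,\pi)$ by $2\cos\theta=2+\lambda'(\xi')-\omega$. The maps $(\omega,\xi')\mapsto\xi=(\pm\theta,\xi')$ are diffeomorphisms onto open subsets of $\T^d$, and $\lambda(\xi)=\omega$. So \eqref{norad} implies, for both signs,
\begin{align}\label{fermi}
\sum_ye^{\mp\im y_1\theta-\im y'\cdot\xi'}\tilde F_y(\omega)=0\quad\text{in }\mathcal D'(\Theta).
\end{align}

Let $G^-_{(n,x')}:=G^1_{(-n,x')}$ and $z:=(G^1-G^-)*F$. In each layer $x_1=n$, only finitely many $z_x$ are nonzero. On $\Theta$, the Fourier transform in $x'$ of $(G^1-G^-)_{(n,x')}(\omega)$ is $-\sin n\theta/\sin\theta$, by \eqref{defG}. Hence by \eqref{fermi},
\begin{align*}
\sum_{x'}\tilde z_{(n,x')}(\omega)e^{-\im x'\cdot\xi'}=-\sum_y\frac{\sin((n-y_1)\theta)}{\sin\theta}e^{-\im y'\cdot\xi'}\tilde F_y(\omega)=0\quad\text{in }\mathcal D'(\Theta).
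\end{align*}
Every point of $J$ has a neighborhood $I$ such that $I\times\Xi\subset\Theta$ for some nonempty open set $\Xi$. The exponentials $e^{-\im x'\cdot\xi'}$ are linearly independent on $\Xi$. So every $\tilde z_x$ vanishes on $I$, and $z_x$ is gapped.

Now let $\chi\in C_c^\infty(J)$. We have shown that
\begin{align*}
v:=\chi(D)(G^1*F)=\chi(D)(G^-*F).
\end{align*}
The first expression vanishes for large positive $x_1$, the second for large negative $x_1$, and both are finitely supported in each layer. So $v$ is bounded and supported on a fixed finite set of sites. Consequently $\chi(D)w^1=\chi(D)u-v$ is an $l^2$ solution of the free equation, say $e^{\im t\Delta}c$. Then
\begin{align*}
c=\int\check\chi(s)\,e^{-\im s\Delta}\big[e^{-\im(t-s)\Delta}u(t-s)\big]\,ds-e^{-\im t\Delta}v(t).
\end{align*}
Both terms tend weakly to $0$ as $t\to\infty$. Hence $c=0$ and $\chi(D)w^1=0$.\qed

\subsection{Proof of the propagation of identities (Proposition \ref{prop:carlson})}\label{sec:carlson}

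Again let $j=1$ and $w=w^1$. We shall interpolate the translates of $w$ by a holomorphic family, and conclude as in Carlson's uniqueness theorem.

Let $X$ be the space of bounded uniformly continuous functions $\R\to l^2(\Z^{d-1})$. Let $w(n)$ be the restriction of $w$ to the layer $x_1=n$. It differs from $u$ at finitely many sites, and equals $u$ for large $n$. So by \eqref{cauchy}, for each $m$ and $n_1$, the sequence $(D^mw(n))_{n\geq n_1}$ is bounded in $X$. With $A:=2-\Delta'-D$, the free equation reads $w(n+1)+w(n-1)=Aw(n)$. Therefore
\begin{align}\label{twostep}
w(n+2)+w(n-2)=(A^2-2)w(n).
\end{align}
The operators $(e^{\im sA}v)(t)=e^{\im s(2-\Delta')}v(t+s)$ form a strongly continuous group of isometries of $X$. Let $\cW$ be the algebra of functions $\varphi(\alpha)=\int b(s)e^{\im s\alpha}\,ds$, with norm $\|b\|_{L^1}$. Then $\varphi\mapsto\varphi(A):=\int b(s)e^{\im sA}\,ds$ is a contractive homomorphism from $\cW$ to the bounded operators on $X$. Put
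\begin{align*}
\kappa(\alpha):=\operatorname{arccosh}\max(1,|\alpha|/2),\qquad\varphi_\zeta:=e^{-2\zeta\kappa}.
\end{align*}

\begin{lemma}\label{lem:kernel}
For $\Re\zeta\geq1$ we have $\|\varphi_\zeta\|_{\cW}\leq C|\zeta|^2$. The map $\zeta\mapsto\varphi_\zeta\in\cW$ is holomorphic for $\Re\zeta>1$.
\end{lemma}

\begin{proof}
The function $\varphi_\zeta$ is even, continuous, and equal to $1$ on $[-2,2]$. For $\alpha=2+\mu$ with $\mu>0$, we have $e^\kappa\geq1+\mu$ and $\kappa'=(\mu(4+\mu))^{-1/2}$. Hence
\begin{align*}
|\varphi_\zeta|\leq(1+\mu)^{-2},\quad|\varphi_\zeta'|\leq C|\zeta|\mu^{-1/2}(1+\mu)^{-2},\quad|\varphi_\zeta''|\leq C|\zeta|^2\mu^{-3/2}.
\end{align*}
So the kernel $b_\zeta(s)=\frac1\pi\int_0^\infty\varphi_\zeta\cos(s\alpha)\,d\alpha$ is bounded. For $|s|\geq1$, write it as $-\frac1{\pi s}\int_2^\infty\varphi_\zeta'\sin(s\alpha)\,d\alpha$. Estimate the part $\mu<1/|s|$ directly, and integrate by parts once more in the rest. This gives $|b_\zeta(s)|\leq C|\zeta|^2\jp s^{-3/2}$. As $b_\zeta(s)$ is holomorphic in $\zeta$ for each $s$, both claims follow.
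\end{proof}

\begin{lemma}\label{lem:poisson}
$w(n+2m)=\varphi_m(A)w(n)$ for all $n\in\Z$ and all integers $m\geq1$.
\end{lemma}

\begin{proof}
For small $\delta>0$, let $\Pi_\delta$ be the spectral projection of $-\Delta'$ onto $[\delta,4d-4-\delta]$, and put $w_\delta(n)=\Pi_\delta w(n)$. We first claim that
\begin{align}\label{kill}
\varphi(A)w_\delta(n)=0\quad\text{if }\varphi\in\cW\text{ has compact support in }(-2-\delta,2+\delta).
\end{align}
Indeed, $\varphi(A)\Pi_\delta$ is the convolution in $t$ with an integrable operator valued kernel. Its symbol $\varphi(2-\Delta'-\omega)\Pi_\delta$ vanishes for $\omega$ outside a compact subset of $J$. So $\varphi(A)\Pi_\delta=\varphi(A)\Pi_\delta\chi(D)$ for some $\chi\in C_c^\infty(J)$, and $\chi(D)w(n)=0$ by Proposition \ref{prop:rellich}.

A direct computation gives
\begin{align*}
(\alpha^2-2)\varphi_1(\alpha)=1+\varphi_1(\alpha)^2-\max(4-\alpha^2,0).
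\end{align*}
This is an identity between the kernels as distributions. We may apply it to the function $s\mapsto e^{\im sA}w_\delta(n)$, which is smooth with bounded derivatives. The last term belongs to $\cW$ and drops out by \eqref{kill}. With $T:=\varphi_1(A)$, \eqref{twostep} thus gives
\begin{align*}
T\big(w_\delta(n+2)+w_\delta(n-2)\big)=(1+T^2)w_\delta(n).
\end{align*}
This says that $z(n):=w_\delta(n+2)-Tw_\delta(n)$ satisfies $z(n)=Tz(n+2)$. Choose $\vartheta\in C_c^\infty(-2-\delta,2+\delta)$ equal to $1$ near $[-2,2]$. By \eqref{kill},
\begin{align*}
z(n)=\varphi_m(A)z(n+2m)=\big((1-\vartheta)\varphi_m\big)(A)\,z(n+2m).
\end{align*}
As $m\to\infty$, $(1-\vartheta)\varphi_m$ tends to $0$ in $H^1(\R)$, hence in $\cW$, while $z(n+2m)$ stays bounded. So $\Pi_\delta(w(n+2)-Tw(n))=z(n)=0$. Since $d\geq2$, the operator $-\Delta'$ has no eigenvalues and $\Pi_\delta\to1$ strongly as $\delta\to0$. Hence $w(n+2)=Tw(n)$, and the lemma follows by iteration.
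\end{proof}

For $\Re\zeta>-1$, define a family $W^\zeta$ layer by layer by
\begin{align*}
W^\zeta(n):=\varphi_{\zeta+2}(A)w(n-4).
\end{align*}
By Lemma \ref{lem:poisson}, $W^m=\tau_{2m\e_1}w$ for $m=0,1,2,\dots$. By Lemma \ref{lem:kernel}, each $D^lW^\zeta_x$ is holomorphic in $\zeta$ with values in the bounded functions of $t$, and is $O(|\zeta+2|^2)$. The same is true of $\overline{D^lW^{\bar\zeta}_x}$.

Substitute $D^lW^\zeta_{x+y}$ and $\overline{D^lW^{\bar\zeta}_{x+y}}$ for the variables $D^lw_x$ and $\overline{D^lw_x}$ of $Q$, and call the result $Q_\zeta$. For $\chi\in C_c^\infty(J)$, the function $\Psi(\zeta)=(\chi(D)Q_\zeta)(0)$ is holomorphic in $\Re\zeta>-1$, and $(\zeta+2)^{-2\deg Q}\Psi(\zeta)$ is bounded. By hypothesis, it vanishes at $\zeta=nL/2$ for all large $n$. Since $\sum1/n=\infty$, these zeros violate the Blaschke condition for a half plane. So $\Psi\equiv0$. Taking $\zeta=0$, we find that $Q_0=Q(\tau_yw)$ is gapped.\qed

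\subsection{Proof of Proposition \ref{prop:signal}}\label{sec:signal}

Let $\mathcal S$ be the class of silent functions which are bounded and holomorphic on some strip around $\R$. By definition, silence is preserved by $N$, by $P(D)$ for real $P$, and by convergence in $\cC$.

\begin{lemma}\label{lem:filter}
If $v\in\mathcal S$ and $\chi\in C_c^\infty(\R)$ is real valued, then $N(\chi(D)v)\in\mathcal S$.
\end{lemma}

\begin{proof}
Fix $c_1,\dots,c_m\in\C$, and for $s\in\R^m$ put
\begin{align}\label{shifts}
v_s(t):=\sum_{l=1}^m\big(c_lv(t-s_l)+\bar c_lv(t+s_l)\big).
\end{align}
For small $s$, Taylor's formula gives
\begin{align*}
v_s=\sum_{n\geq0}\frac2{n!}\Re\Big(\sum_lc_l(\im s_l)^n\Big)D^nv,
\end{align*}
with convergence in $\cC$. The coefficients are real, so $v_s$ is silent for small $s$. Now let $q\in\cM$ and $\chi_1\in C_c^\infty(J)$. The function $s\mapsto(\chi_1(D)q(v_s))(0)$ is real analytic on $\R^m$, because $v$, $\bar v$ and their derivatives are bounded and holomorphic on a strip. It vanishes near $0$, hence everywhere. So $v_s$ is silent for all $s$.

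Since $\chi$ is real,
\begin{align*}
(\chi(D)v)(t)=\int_0^\infty\big(\check\chi(s)v(t-s)+\overline{\check\chi(s)}v(t+s)\big)\,ds.
\end{align*}
This is a limit in $\cC$ of Riemann sums of the form \eqref{shifts}. So $\chi(D)v$ and $N(\chi(D)v)$ are silent. The latter is bounded and has compact spectrum, so it is bounded and holomorphic on every horizontal strip.
\end{proof}

\begin{lemma}\label{lem:reflect}
Let $v\in\mathcal S$, let $A\subset\spec(v)$ be finite, and let $\delta>0$. Then there is $v'\in\mathcal S$ such that $\spec(v')$ $\delta$-approximates $RA$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ so that $(2k+1)\varepsilon$ is smaller than $\delta$ and than the distance between any two distinct points of $A$. For $\omega\in A$, choose a real $\chi_\omega\in C_c^\infty(\omega-\varepsilon,\omega+\varepsilon)$ equal to $1$ near $\omega$. Then $v_\omega:=\chi_\omega(D)v$ is real analytic and not identically zero. By Lemma \ref{lem:filter},
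\begin{align*}
v'_c:=N\Big(\sum_{\omega\in A}c_\omega v_\omega\Big)\in\mathcal S\qquad\text{for all }c\in\R^A.
\end{align*}
This is a polynomial in $c$. The coefficient of $c_\omega^{2k+1}$ is $N(v_\omega)\neq0$, whose spectrum lies within $(2k+1)\varepsilon$ of $\omega$. For $\omega'\neq\omega$, the coefficient of $c_\omega^{2k}c_{\omega'}$ is
\begin{align*}
(k+1)|v_\omega|^{2k}v_{\omega'}+k|v_\omega|^{2k-2}v_\omega^2\,\overline{v_{\omega'}}.
\end{align*}
The spectra of the two terms lie within $(2k+1)\varepsilon$ of $\omega'$ and of $2\omega-\omega'$ respectively, so they are disjoint. The second term is a product of nonzero real analytic functions, so it is not zero. Thus the $\delta$-neighborhood of each point of $RA$ meets the spectrum of some coefficient. Lemma \ref{lem:poly} completes the proof.
\end{proof}

We now show by induction on $m$ that $R^m\spec(v)\cap J=\emptyset$ for all $v\in\mathcal S$. For $m=0$ this holds because silent functions are gapped. Suppose that it holds for $m$, and that $R^{m+1}\spec(v)$ meets $J$ for some $v\in\mathcal S$. Then $R^m(RA)$ meets $J$ for some finite $A\subset\spec(v)$. If $v'$ is given by Lemma \ref{lem:reflect}, then $R^m\spec(v')$ $(3^m\delta)$-approximates $R^m(RA)$. For small $\delta$ it therefore meets the open set $J$, a contradiction.\qed

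\appendix

\section{Breathers with two frequencies}

Small solutions with two frequencies were constructed in \cite{M1} for $d=1$ and $a\equiv1$. We include a short proof of the corresponding fact for \eqref{eq}. The hypothesis below defines a nonempty open subset of $\cP_\rho$, and also of $\cP_\infty$.

\begin{proposition}
Suppose that $V(x)\to0$ as $|x|\to\infty$, and that $H$ has spectrum both below $0$ and above $4d$. Then \eqref{eq} has breathers which are not standing waves.
\end{proposition}

\begin{proof}
The bottom $e_-<0$ and the top $e_+>4d$ of the spectrum are isolated eigenvalues. They are simple by the Perron--Frobenius theorem, applied for $e_+$ after conjugation by $(-1)^{|x|_1}$. Let $\phi_\pm$ be real normalized eigenfunctions.

Let $Y^l$ be the space of sequences $U=(U_n)_{n\in\Z}$ in $l^2(\Z^d;\R)$ with $\sum\jp n^l\|U_n\|<\infty$. The ansatz $u=\sum_nU_ne^{-\im(\omega+n\nu)t}$ turns \eqref{eq} into
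\begin{align*}
(H-\omega-n\nu)U_n+af(U)_n=0,\qquad n\in\Z.
\end{align*}
Here $f(U)$ is given by convolutions, and is a continuous polynomial map of $Y^0$ which vanishes to third order at $0$. At $(\omega,\nu)=(e_-,e_+-e_-)$, the linear part is a Fredholm operator $Y^1\to Y^0$. Its kernel and cokernel are spanned by $\phi_-$ in the component $n=0$ and $\phi_+$ in the component $n=1$.

Lyapunov--Schmidt reduction leaves two real analytic equations for $\omega$, $\nu$ and the amplitudes $z_\pm$ of $\phi_\pm$. By the symmetries $U_n\mapsto\pm(-1)^nU_n$, the equation belonging to $\phi_\pm$ is odd in $z_\pm$. After division by $z_\pm$, the equations read
\begin{align*}
e_--\omega+O(|z|^2)=0,\qquad e_+-\omega-\nu+O(|z|^2)=0.
\end{align*}
The implicit function theorem gives $(\omega,\nu)$ for all small $z$, with $\omega<0$ and $\omega+\nu>4d$. So \eqref{breather} holds, and the solution is not a standing wave if $z_-z_+\neq0$.
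\end{proof}

\end{document}
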